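\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}\newcommand{\I}{\mathbb I}\newcommand{\bS}{\mathbb S}
\newcommand{\M}{\mathcal M}\newcommand{\U}{\mathcal U}\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}\newcommand{\la}{\lessapprox}

\title[Strichartz estimates and large-data energy-critical NLS]{Sharp Strichartz estimates and large-data energy-critical NLS on $\R\times\bS^3$ and $\T\times\bS^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
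We prove that the defocusing cubic nonlinear Schr\"odinger equation is globally well-posed for all data in the energy space on $\R\times\bS^3$ and on $\T\times\bS^3$, and that the focusing equation is globally well-posed below the ground state threshold. On $\R\times\bS^3$ this removes the smallness assumption of Deng, Zhang and Zhao. On $\T\times\bS^3$ even the small-data problem was open. We also prove their two conjectured Strichartz estimates, on $\R\times\T$ and on $\R\times\bS^3$, without loss above the critical exponents $3$ and $10/3$, and with an $N^\e$ loss otherwise. The main tools are the square sieve, bilinear oscillatory integral estimates and decoupling.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $\X$ be the line $\R$ or the circle $\T=\R/2\pi\Z$, and let $\M=\X\times\bS^3$ carry the product metric. This paper concerns the Cauchy problem
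\begin{equation}\label{nls}
iu_t+\Delta u=\pm|u|^2u,\qquad u(0)=u_0\in H^1(\M).
\end{equation}
Its flow preserves the energy and the mass,
\[
E(u)=\frac12\int_\M|\nabla u|^2\pm\frac14\int_\M|u|^4,\qquad M(u)=\frac12\int_\M|u|^2 .
\]
Since $\dim\M=4$, the problem is energy-critical.

On $\R^4$ the large-data theory is due to Ryckman and Visan \cite{RV} and Dodson \cite{Dod}. On flat periodic domains, the small-data results of Herr, Tataru and Tzvetkov \cite{HTT11,HTT14} were followed by the large-data results of Ionescu and Pausader \cite{IPa,IPb}, Yue \cite{Yue} and Kwak \cite{Kw}. Spherical factors were first treated at the critical level in dimension three \cite{Her,HS,PTW}.

In dimension four, Deng, Zhang and Zhao \cite{DZZ} proved local and small-data global well-posedness on $\R\times\bS^3$. They removed a logarithm from the bilinear eigenfunction estimate of Burq, G\'erard and Tzvetkov \cite{BGT} on $\bS^3$, and combined this with an anisotropic $L^4$ estimate on $\R\times\T$. They left open the large-data problem, the case of $\T\times\bS^3$ (see also \cite{Zh}), and all scale-invariant Strichartz estimates below $L^4$, for which they made two conjectures. Their eigenfunction estimate has since been extended to general manifolds by Gan, Zhang and Zhu \cite{GZZ}. To our knowledge the other questions have remained open, and they are our subject.

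Our first step is arithmetic. The spectrum of $1-\Delta_{\bS^3}$ consists of the squares, and we majorize their indicator function by Heath-Brown's square sieve \cite{HB}. In physical space this compares a level set of the solution with its translates by rational times, where the flow on $\X$ is easy to control.

The second step transfers the resulting estimate to $\M$. As in the work of Huang and Sogge on Zoll manifolds \cite{HuS}, we use Lee's bilinear oscillatory integral theorem \cite{Lee}. Below $L^4$ that theorem can be summed over the eigenvalues only in $\ell^{p/2}$, rather than in $\ell^2$. We recover the loss by decoupling \cite{BD} and by an improved anisotropic estimate for sparse spectra.

For the nonlinear problem we use the frames and the extinction property of \cite{IPa,IPb}. Following an idea of Kwak \cite{Kw}, we study the scattering of weak limits and do without stability theory. Bessel's inequality then bounds the total size of all bubbles.

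\subsection{Statement of main results}
Let $\widehat\X$ be $\R$ or $\Z$, with Lebesgue or counting measure, and let $\I=[0,2\pi]$. For $h\in L^2(\widehat\X\times\Z)$ put
\[
\U h(t,x)=\sum_k\int_{\widehat\X}e^{ix\omega-it(\omega^2+k^2)}h(\omega,k)\,d\omega .
\]
This is the trace on a slice of a free wave on $\X\times\T$.

\begin{theorem}[Anisotropic Strichartz estimate]\label{T1}
Let $p_\R=3$ and $p_\T=\frac{10}3$. If $h$ is supported in any square of side $N\ge1$ and $p>p_\X$, then
\begin{equation}\label{aniso}
\|\U h\|_{L^p(\I\times\X)}\lesssim_p N^{1-\frac3p}\|h\|_2 .
\end{equation}
At $p=p_\X$ this holds with an extra factor $N^\e$. If $\X=\R$ and $2\le p\le3$, the left side is $\lesssim_\e N^\e\|h\|_2$.
\end{theorem}

\begin{remark}\label{rudin}
For $\X=\R$ this proves \cite[Conjecture 7.1]{DZZ} for $p>3$, and up to $N^\e$ for the remaining $p$. It was known for $p=2$ and $p\ge4$. The choice $h=\one_{[0,1]}(\omega)a_k$ shows that removing $N^\e$ for some $p\in(2,3]$ would prove that the squares form a $\Lambda(p)$ set. This is a long-standing problem of Rudin \cite{Rud}; see \cite{Dem} for recent work.
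\end{remark}

\begin{theorem}[Strichartz estimate]\label{T2}
Let $r_\R=\frac{10}3$ and $r_\T=\frac72$. For $p>r_\X$,
\begin{equation}\label{str}
\|e^{it\Delta}P_{\le N}f\|_{L^p(\I\times\M)}\lesssim_p N^{2-\frac6p}\|f\|_2 .
\end{equation}
At $p=r_\X$ this holds with an extra factor $N^\e$. If $\X=\R$ and $2\le p\le\frac{10}3$, the left side is $\lesssim_\e N^{\frac12-\frac1p+\e}\|f\|_2$.
\end{theorem}

\begin{remark}
For $\X=\R$ this proves \cite[Conjecture 7.2]{DZZ} for $p>\frac{10}3$, and up to $N^\e$ for the remaining $p$. By the examples in \cite[Section 7]{DZZ}, the powers of $N$ in both theorems, and the thresholds $p_\R$ and $r_\R$, are optimal.
\end{remark}

Let $W(\zeta)=(1+|\zeta|^2/8)^{-1}$ be the ground state on $\R^4$. Fix $c_\M>0$ such that
\begin{equation}\label{sob}
\|u\|_4^2\le\|\nabla W\|_2^{-1}\big(\|\nabla u\|_2^2+c_\M\|u\|_2^2\big),\qquad u\in H^1(\M).
\end{equation}
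On $\R\times\bS^3$ one may take $c_\M=1$: apply the sharp Sobolev inequality on $\R^4$ to $U(e^xy)=e^{-x}u(x,y)$. On $\T\times\bS^3$ such a constant exists by \cite{HV}.

\begin{theorem}[Global well-posedness]\label{T3}
Let $\M=\R\times\bS^3$ or $\T\times\bS^3$, and let $u_0\in H^1(\M)$. In the focusing case only, assume that
\[
\|\nabla u_0\|_2^2+c_\M\|u_0\|_2^2<\|\nabla W\|_2^2,\qquad E(u_0)+c_\M M(u_0)<\tfrac14\|\nabla W\|_2^2 .
\]
Then \eqref{nls} has a unique solution $u\in C(\R;H^1)\cap X^1_{\rm loc}(\R)$. It conserves mass and energy, and on bounded time intervals the flow map is locally Lipschitz. If $u_0\in H^s$ with $s>1$, then $u\in C(\R;H^s)$.
\end{theorem}

\begin{table}[h]
\caption{Global well-posedness of \eqref{nls} in the energy space}
\begin{tabular}{|c|c|c|}\hline
Geometry&Small data&Large data\\\hline
$\R\times\bS^3$&Deng--Zhang--Zhao \cite{DZZ}&Theorem \ref{T3}\\\hline
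$\T\times\bS^3$&Theorem \ref{T3}&Theorem \ref{T3}\\\hline
\end{tabular}
\end{table}

\subsection{Organization of the paper}
Section \ref{S2} contains kernel bounds and an $\e$-removal argument. Sections \ref{S3}, \ref{S4} and \ref{S5} prove Theorems \ref{T1}, \ref{T2} and \ref{T3}. Section \ref{S6} lists what remains open.

\subsection{Notation}
We write $A\la B$ if $A\le C_\e N^\e B$ for every $\e>0$, and we may assume that $N$ is large. We fix a Schwartz function $\varphi$ with $\varphi,\widehat\varphi\ge0$, $\operatorname{supp}\widehat\varphi\subset[-1,1]$ and $\varphi\ge1$ on $[-2\pi,2\pi]$. By time translation, linear estimates on $\I$ are equivalent to estimates on $\R$ with the weight $\varphi(t)$.

\section{Preliminaries}\label{S2}

\subsection{Spectral theory and Littlewood--Paley projectors}
The operator $\Lambda=(1-\Delta_{\bS^3})^{1/2}$ has eigenvalues $k=1,2,\dots$, with eigenspaces $E_k$. In linear estimates we replace $\Delta$ by $\partial_x^2-\Lambda^2$, which changes only a phase. Let $r$ be the distance on $\bS^3$. With respect to normalized measure, the projection onto $E_k$ has kernel $k\sin(kr)/\sin r$. Hence, for even $m$,
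\begin{equation}\label{ker}
m(\Lambda)\text{ has kernel }-\frac{\vartheta'(r)}{2\sin r},\qquad\vartheta(r)=\sum_{k\in\Z}m(k)e^{ikr},
\end{equation}
and a kernel $\mathsf K(r)$ acts on $E_k$ as the scalar
\begin{equation}\label{eig}
\frac2{\pi k}\int_0^\pi\mathsf K(r)\sin(kr)\sin r\,dr .
\end{equation}

Fix an even $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For dyadic $N$ let $P_{\le N}=\chi(D_x/N)\chi(\Lambda/N)$, and let $P_N=P_{\le N}-P_{\le N/2}$, $P_1=P_{\le1}$. By \eqref{ker} and Poisson summation, $P_{\le N}$ has kernel $O(N^4(1+N\operatorname{dist})^{-10})$. This gives Bernstein's inequalities. In normal coordinates dilated by $N$, the kernel converges pointwise to that of the multiplier $\chi(\xi_1)\chi(|\xi'|)$ on $\R\times\R^3$. We write $\dot P_K$, $K\in2^\Z$, for the corresponding Euclidean projectors.

\subsection{Kernel bounds}
Define
\[
\Theta(t)=\Theta_N(t)=\max_{q\ge1,\ a\in\Z}\big(q+N^2|qt/2\pi-a|\big)^{-1}.
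\]
Dirichlet's theorem gives $\Theta\gtrsim N^{-1}$. Inspecting the cases $a=0$ and $a\ne0$ gives
\begin{equation}\label{ext}
\Theta(t)\lesssim T^{-1}\quad\text{for }TN^{-2}\le|t|\le T^{-1},\ T\ge1 .
\end{equation}
For $\chi_1=\chi$ or $\chi^2$, and for either choice of $\X$,
\begin{equation}\label{weyl}
\sup_x\Big|\int_{\widehat\X}\chi_1(\omega/N)e^{ix\omega-it\omega^2}d\omega\Big|\lesssim N\Theta(t)^{1/2}.
\end{equation}
On $\T$ this is Weyl's inequality, in the form of \cite{Bou93} or \cite[Lemma 2.2]{KV16}. On $\R$ it is the dispersive estimate.

\begin{lemma}\label{disp}
The kernel of $e^{it\Delta}P_{\le N}$ is $O(N^4\Theta(t))$. For $2\le p<4$,
\[
\|e^{it\Delta}P_{\le N}^2\|_{L^{p'}\to L^p}\lesssim\big(N^4\Theta(t)^{3/2}\big)^{1-2/p}.
\]
\end{lemma}
\begin{proof}
Take $m(k)=\chi_1(k/N)e^{-itk^2}$ in \eqref{ker}, and put $L=N\Theta^{1/2}\gtrsim1$. By \eqref{weyl} and Bernstein's inequality, $|\vartheta^{(j)}|\lesssim N^jL$. Since $\vartheta'$ vanishes at $0$ and $\pi$, the kernel on $\bS^3$ is $O(N^2L)$. With \eqref{weyl} this proves the first claim.

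For dyadic $s\le\min(\frac12,L^{-1})$, the part of that kernel with $s/2<\sin r\le s$ is $O(NL/s)$. Its $L^2$ operator norm is $O(Ls)$, as one sees by integrating by parts in \eqref{eig} and using $|\sin kr|\le k\sin r$. The rest of the kernel is $O(NL^2)$, and by subtraction it has $L^2$ operator norm $O(1)$. Interpolation bounds the $L^{p'}\to L^p$ norm on $\bS^3$ by
\[
(NL^2)^{1-2/p}+\sum_s(NL/s)^{1-2/p}(Ls)^{2/p}\lesssim(NL^2)^{1-2/p}.
\]
The norm on $\X$ is $O(L^{1-2/p})$, and the two bounds multiply.
\end{proof}

\subsection{Large values and removal of $\e$}
The next lemma is a version of an argument of Bourgain \cite{Bou89,Bou93}.

\begin{lemma}\label{LV}
Let $0<\gamma\le1$. Let $S(t)$ map a Hilbert space to $L^p$, with $\|S(t)S(t')^*\|_{L^{p'}\to L^p}\lesssim\Theta(t-t')^\gamma$. If $\|h\|=1$ and $\eta\ge N^{-\gamma/2+\e}$, then the set $\Omega=\{t\in\I:\|S(t)h\|_p>\eta\}$ satisfies
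\[
|\Omega|\lesssim_\e N^{-2}\eta^{-2/\gamma-\e}.
\]
\end{lemma}
\begin{proof}
We may assume $\eta\lesssim1$. By duality, $\eta^2|\Omega|^2\lesssim\iint_{\Omega^2}\Theta(t-t')^\gamma$. Put $R=C\eta^{-2/\gamma}$ with $C$ large, so that the region $\Theta\le1/R$ can be absorbed into the left side. Elsewhere
\[
\Theta(t)^\gamma\lesssim\sum_{QB\lesssim R}(QB)^{-\gamma}\sum_{q\sim Q,\ q\le R}\ \sum_{a\in\Z}\varphi\Big(\frac{N^2}B\Big(\frac t{2\pi}-\frac aq\Big)\Big),
\]
with $Q,B\ge1$ dyadic. Let $d(n)=\#\{q\le R:q\mid n\}$. The double sum over $q,a$ has Fourier coefficients $O(QBN^{-2}d(n))$, which vanish for $|n|>N^2$. Therefore
\[
|\Omega|^2\lesssim R(\log R)^2N^{-2}\sum_{|n|\le N^2}d(n)|\widehat{\one_\Omega}(n)|^2 .
\]
The term $n=0$ is absorbed, because $R\lesssim N^{1-2\e}$. For each integer $j\ge1$,
\[
\sum_{0<|n|\le N^2}d(n)^j\le2N^2\sum_{q_1,\dots,q_j\le R}\operatorname{lcm}(q_1,\dots,q_j)^{-1}\lesssim_jN^2R .
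\]
So the terms with $d(n)>DR^{\e'}$ are also absorbed, if $j$ and $D$ are large in terms of $\e'$. By Plancherel the other terms contribute $O(R^{1+2\e'}N^{-2}|\Omega|)$. Take $\e'=\gamma\e/4$.
\end{proof}

For $h$ supported in a square of side $N$, a Galilean transformation reduces us to $|\omega|\le N$ and $|k-k_0|\le N$, with $k_0\in\Z$. Put
\begin{equation}\label{S1}
S(t)h=N^{-1+1/p}\,\U\big[\chi(\omega/N)\chi((k-k_0)/N)h\big](t,\cdot).
\end{equation}
By \eqref{weyl}, this satisfies the hypothesis of Lemma \ref{LV} with $\gamma=1-1/p$, for $2\le p\le\infty$. By Lemma \ref{disp}, so does $S(t)=N^{-2+4/p}e^{it\Delta}P_{\le N}$, with $\gamma=\frac32(1-\frac2p)$, for $2<p<4$.

\begin{proposition}\label{rem}
If \eqref{aniso} holds with an $N^\e$ loss at some $p_0\in[3,4)$, it holds without loss for all $p>p_0$. The same is true of \eqref{str} if $p_0\in[\frac{10}3,4)$.
\end{proposition}
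\begin{proof}
By interpolation with $L^\infty$ we may assume $p<4$. Let $u$ be the wave, with normalized data $h$, and let $(a,d)=(1,1)$ or $(2,4)$ in the two cases. We want $\|u\|_p^p\lesssim N^{ap-d-2}$. In both cases $\gamma p>2$, so by Lemma \ref{LV} the times with $\|S(t)h\|_p>N^{-\gamma/4}$ contribute $O(N^{ap-d-2})$. At all other times, Bernstein's inequality gives $|u|\lesssim N^{a-\gamma/4}$. These times contribute $\la N^{(a-\gamma/4)(p-p_0)}N^{ap_0-d-2}$, which is smaller.
\end{proof}

\section{The anisotropic estimate: Proof of Theorem \ref{T1}}\label{S3}

We begin with some $L^4$ bounds.

\begin{lemma}\label{L4}
Let $K,M\ge1$ and $\cK\subset\Z\cap[K,K+M]$. Let $\|h\|_2=1$, with $h$ supported where $k\in\cK$ and $\omega$ lies in an interval of length $M$. Then $\|\U h\|_{L^4(\I\times\X)}^4$ is bounded by a constant times each of the following:
\begin{enumerate}
\item[(a)] $M^\e(1+M^2/K)$;
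\item[(b)] $(KM)^\e|\cK|$, if $\X=\T$;
\item[(c)] $(KM)^\e(|\cK|^{1/2}+|\cK|M/K)$, if $\X=\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Plancherel and Cauchy--Schwarz to $\varphi(t)(\U h)^2$. It then suffices to bound, uniformly in $C$, the measure of
\[
\{(v,k,k')\in\widehat\X\times\cK^2:\ |v|\le M,\ |v^2+2k^2+2k'^2-C|\le2\}.
\]
Write $2k^2+2k'^2=m^2+d^2$, with $m=k+k'\ge2K$ and $|d|\le M$. Then $m$ takes $O(1+M^2/K)$ values. For each of them, $(v,d)$ ranges over a set of measure $O(M^\e)$, by the divisor bound or by \cite[Lemma 2.1]{TT}. This proves (a).

For (b), fix $k$ and apply the divisor bound to $v^2+2k'^2$.

For (c), consider $|v|\sim V\ge1$, including $|v|\le1$ in the case $V=1$. Each pair $(k,k')$ allows a set of $v$ of measure $O(1/V)$. Also $k^2+k'^2$ lies in an interval of length $O(V^2)$, so the number of pairs is $O(\min\{(KM)^\e V^2,\ |\cK|(1+V^2/K)\})$. Sum over dyadic $V\lesssim M$.
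\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We treat $k>0$, $k<0$ and $k=0$ separately. The last term is a unimodular multiple of a term with $k=1$. So we may assume $k\in[K,K+N]$ with $K\ge1$, and also $|\omega|\le N$ and $\|h\|_2=1$. Put $u=\U h$. Orthogonality gives $\|u\|_{L^2(\I\times\X)}\sim1$. By interpolation and Proposition \ref{rem}, it is enough to treat $p=p_\X$ with an $N^\e$ loss. If $K\ge N^2$, this follows from Lemma \ref{L4}(a). So assume $1\le k\le2N^2$.

Let $\Sigma=\{(t,x)\in\I\times\X:|u|>\lambda\}$. Since $\|u\|_2\lesssim1$ and $|u|\lesssim N$, it suffices to prove, for $N^\e\le\lambda\lesssim N$, that
\begin{equation}\label{goal}
|\Sigma|\la\lambda^{-3}\quad(\X=\R),\qquad|\Sigma|\la N^{1/3}\lambda^{-10/3}\quad(\X=\T).
\end{equation}
Let $e(t)$ be the measure of the slice of $\Sigma$ at time $t$, and let $m(t)=\|u(t)\|_{L^2(\X)}^2$. The function $m$ is a trigonometric polynomial with frequencies $k^2-k'^2$. Each nonzero integer has $\la1$ such representations, so
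\begin{equation}\label{em}
e\le\lambda^{-2}m,\qquad\|m\|_{L^2(\I)}\la1 .
\end{equation}

\emph{The sieve.} Let $N^\e\le Q\lesssim N^2$. Let $\mathcal P$ be the set of primes in $[Q^{1/2},2Q^{1/2}]$, so that $|\mathcal P|\gtrsim Q^{1/2}/\log N$. Let $\mathcal Q$ be the set of products of two distinct primes in $\mathcal P$. In terms of Jacobi symbols,
\[
0\le\nu(n):=\frac1{|\mathcal P|^2}\Big(\sum_{\ell\in\mathcal P}\Big(\frac n\ell\Big)\Big)^2\le\frac1{|\mathcal P|}+\frac2{|\mathcal P|^2}\sum_{q\in\mathcal Q}\Big(\frac nq\Big).
\]
Each of our $k$ has $O(\log N)$ prime factors, so $\nu(k^2)\ge\frac14$.

Put $f=\one_\Sigma u/|u|$ and $F(t)=e^{-it\partial_x^2}f(t)$ for $t\in[0,2\pi)$. Extend $F$ and $e$ periodically, and let $F_n=\int_\I e^{int}F(t)\,dt$. Pairing $u$ with $f$ gives
\[
\lambda^2|\Sigma|^2\lesssim\sum_k\|F_{k^2}\|_2^2\lesssim\sum_{n\in\Z}\nu(n)\|F_n\|_2^2 .
\]
By the Gauss sum formula, $(\frac nq)$ is a linear combination of the $e^{2\pi ian/q}$ with $(a,q)=1$, with coefficients of modulus $q^{-1/2}$. Plancherel's theorem now gives
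\begin{equation}\label{sieve}
\lambda^2|\Sigma|^2\la Q^{-1/2}|\Sigma|+\mathcal O,\qquad
\mathcal O=Q^{-3/2}\sum_{q\in\mathcal Q}\sum_{\substack{|a|\le q/2\\(a,q)=1}}\int_\I\Big|\Big\langle F\Big(t+\frac{2\pi a}q\Big),F(t)\Big\rangle\Big|\,dt .
\end{equation}

\textbf{Case 1: $\X=\R$.} By the dispersive estimate, the integrand is $O(|a/q|^{-1/2}e(t)e(t+2\pi a/q))$. Using \eqref{em},
\[
\mathcal O\lesssim\frac1{\lambda^2Q}\sum_{\substack{1\le A\le4Q\\\rm dyadic}}A^{-1/2}\sum_{q\in\mathcal Q}\sum_{a\in\Z}\varphi(a/A)\int_\I e(t)m(t+2\pi a/q)\,dt .
\]
Expand $m$ in its Fourier series. By Poisson summation, $\sum_a\varphi(a/A)e^{2\pi ian/q}$ is $O(A)$, and it vanishes unless $\operatorname{dist}(n,q\Z)\le q/A$. If $|n|>8Q/A$, this forces $q$ to divide one of $O(Q/A)$ nonzero integers of size $N^{O(1)}$, which leaves $\la Q/A$ values of $q$. For the other $n$ we use $|\mathcal Q|\lesssim Q$. Summing over $A$, and then using \eqref{em} and $|\widehat e(n)|\le|\Sigma|$, we obtain
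\[
\mathcal O\la\lambda^{-2}\sum_n|\widehat e(n)||\widehat m(n)|\Big(1+\frac{Q^{1/2}}{(1+|n|)^{1/2}}\Big)\la\lambda^{-4}+Q^{1/2}\lambda^{-2}|\Sigma| .
\]
With $Q=\lambda^2$, \eqref{sieve} becomes $\lambda^2|\Sigma|^2\la\lambda^{-1}|\Sigma|+\lambda^{-4}$. This is \eqref{goal}.

\textbf{Case 2: $\X=\T$ and $\lambda\le N^{1/2+\e}$.} For odd $q$ and $(a,q)=1$, the operator $e^{2\pi i(a/q)\partial_x^2}$ is a linear combination of the translations by $2\pi b/q$, with coefficients of modulus $q^{-1/2}$. Let $A_q$ denote averaging over the subgroup $(\frac{2\pi}q\Z/2\pi\Z)^2$ of $\T_t\times\T_x$. Then
\[
\mathcal O\lesssim\sum_q\langle\one_\Sigma,A_q\one_\Sigma\rangle=\sum_q\|A_q\one_\Sigma\|_2^2 .
\]
Write $\xi=(\omega,k)$. The function $A_q|u|^2$ is the sum of the squared moduli of the parts of $u$ on which $(\omega,|\xi|^2)$ is fixed modulo $q$. Each such part involves at most four classes of $\xi$ modulo $q$. Hence
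\[
A_q\one_\Sigma\le\lambda^{-2}A_q|u|^2\le4\lambda^{-2}(1+B_q),\qquad
B_q=\sum_{\substack{\xi\equiv\xi'\ (q)\\\xi\ne\xi'}}h(\xi)\overline{h(\xi')}e^{ix(\omega-\omega')-it(|\xi|^2-|\xi'|^2)} .
\]
Pairing this with $A_q\one_\Sigma$ gives $\|A_q\one_\Sigma\|_2^2\lesssim\lambda^{-2}|\Sigma|+\lambda^{-4}\|B_q\|_2^2$.

Split $B_q$ into $O(1+N/Q)$ pieces $B_{q,\beta}$, according to the value of $k-k'=q\beta$. The terms in $\|B_{q,\beta}\|_2^2$ are quadruples with
\[
\xi_1-\xi_2=\xi_4-\xi_3\ne0,\qquad|\xi_1|^2+|\xi_3|^2=|\xi_2|^2+|\xi_4|^2 .
\]
Each quadruple occurs for $\la1$ pairs $(q,\beta)$, since $q$ divides $\xi_1-\xi_2$. Given $\xi_1$ and $\xi_3$, the point $\xi_2$ lies on a circle and has $\la1$ possible values. The same holds with the two pairs exchanged. The arithmetic--geometric mean inequality therefore gives $\sum_{q,\beta}\|B_{q,\beta}\|_2^2\la1$, so that $\sum_q\|B_q\|_2^2\la1+N/Q$. Now \eqref{sieve} yields
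\[
|\Sigma|\la\lambda^{-2}Q^{-1/2}+\lambda^{-4}Q+\lambda^{-3}(1+N/Q)^{1/2}.
\]
With $Q=\lambda^{2/3}N^{1/3}$, the right side is $O(N^{1/3+\e}\lambda^{-10/3})$.

\textbf{Case 3: $\X=\T$ and $\lambda>N^{1/2+\e}$.} Apply Lemma \ref{LV} to \eqref{S1} with $p=\infty$ and $\eta=\lambda/N$. It shows that $\Omega=\{t\in\I:e(t)>0\}$ has measure $\la\lambda^{-2}$. By \eqref{em},
\[
|\Sigma|\le|\Omega|^{1/2}\|e\|_2\la\lambda^{-3}\lesssim N^{1/3}\lambda^{-10/3}.\qedhere
\]
\end{proof}

\section{The Strichartz estimate: Proof of Theorem \ref{T2}}\label{S4}

In this section $p=r_\X$, $q=p/2$ and $\kappa=\frac1q-\frac12$. By Proposition \ref{rem} and interpolation with $L^2$, it suffices to prove \eqref{str} at this $p$ with an $N^\e$ loss. We use two known results.

\begin{theorem}[Bourgain--Demeter \cite{BD}]\label{BD}
Let $2\le p\le4$, and let $S$ run over a grid of squares of side $L\ge1$ that meet the disc $\{|\mu|\lesssim N\}\subset\R^2$. If $\widehat{F_S}$ is supported in $\{(\mu,\tau):\mu\in3S,\ |\tau+|\mu|^2|\lesssim L^2\}$, then
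\[
\Big\|\sum F_S\Big\|_{L^p(\R^3)}\la\Big(\sum\|F_S\|_p^2\Big)^{1/2}.
\]
\end{theorem}

\begin{theorem}[{Lee \cite[Theorem 1.1]{Lee}; see also \cite[Section 3]{BS}}]\label{Lee}
Let $a_1,a_2$ be smooth amplitudes, supported in a fixed bounded set of $(\rho,w,\eta)\in\R\times\R^2\times\R^2$, whose $\eta$-supports are $\frac14$-separated. Let $\Phi_1,\Phi_2$ be sufficiently small smooth perturbations of $-w\cdot\eta+\frac12\rho|\eta|^2$. Then, for $q\ge\frac53$ and $\lambda\ge1$,
\[
\Big\|\prod_{j=1}^2\int e^{i\lambda\Phi_j}a_j\,g_j(\eta)\,d\eta\Big\|_{L^q_{\rho,w}}\lesssim_\e\lambda^{-3/q+\e}\|g_1\|_2\|g_2\|_2 ,
\]
uniformly for phases and amplitudes in bounded subsets of $C^\infty$.
\end{theorem}

By Khintchine's inequality, Theorem \ref{Lee} also holds for Hilbert-valued $g_j$, with the product of the norms on the left.

\subsection{Reduction to an oscillatory integral}
Fix a small constant $c>0$. At the cost of a factor $\log N$, assume that $K\le k\le(1+c)K$, with $K\lesssim N$. If $K\lesssim1$, use Theorem \ref{T1} and Bernstein's inequality on $\bS^3$. So let $K$ be large.

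Take $0\le b\in C_c^\infty((-c,c))$ with $b(0)=1$. By \eqref{eig}, every $f\in E_k$ satisfies
\[
\int_{\bS^3}e^{ik\arccos(y\cdot z)}b(y\cdot z)f(z)\,dz=c_kk^{-1}f(y),\qquad|c_k|\ge\operatorname{Im}c_k\gtrsim1 .
\]
After finite decompositions and rotations, we may assume that $y$ is within $O(c)$ of the basis vector $e_4$ and that $z$ is within $O(c)$ of $e_1$. This neighborhood of $e_1$ is foliated by the images of $\bS^2=\{z_4=0\}$ under small rotations of the $(e_1,e_4)$-plane. We apply Minkowski's inequality in the angle of rotation, undo the rotation, and use the first three components of $y$ as coordinates. It then suffices to prove
\begin{equation}\label{model}
\|Tg\|_{L^p(\R\times\X\times\R^3)}\la K^{1-6/p}\|g\|_2 ,
\end{equation}
where $Tg(t,x,y)=\varphi(t)\,\U h^y(t,x)$ and
\[
h^y(\omega,k)=\zeta(y)\int_{\bS^2}e^{ik\arccos(y\cdot z)}b(y\cdot z)g(\omega,k,z)\,dz .
\]
Here $\zeta$ is a radial bump supported in $|y|\lesssim c$. The function $g$ is supported where $|\omega|\lesssim N$, $K\le k\le(1+c)K$, and $z$ lies in a cap of radius $O(c)$.

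The operator $T$ commutes with rotations of $\R^3$, so any cap may be centered at $e_1$. In the coordinates $z=(\sqrt{1-|\xi|^2},\xi)$ and $y=(\cos s,\sigma\sin s)$, with $\xi,\sigma\in\R^2$, Taylor's formula gives
\begin{equation}\label{phase}
\arccos(y\cdot z)=s+\psi,\qquad\psi=-\sigma\cdot\xi+\tfrac12\cot s\,\big(|\xi|^2-(\sigma\cdot\xi)^2\big)+O(|\xi|^3).
\end{equation}
The remainder is smooth, and $|\sigma|,|s-\frac\pi2|\lesssim c$. Below, $K^{-1/2}\le\theta\lesssim c$. A \emph{$\theta$-cap} is a cap of radius $\theta$ in $z$, and a \emph{$\theta$-square} is a square of side $K\theta$ in $(\omega,k)$.

\subsection{Decoupling and a bilinear estimate}

\begin{lemma}\label{dec}
Let $g$ be supported in a $\theta$-cap, and let $g_S$ be its restrictions to a grid of $\theta$-squares. Then
\[
\|Tg\|_p\la\Big(\sum_S\|Tg_S\|_p^2\Big)^{1/2}+N^{-10}\|g\|_2 .
\]
\end{lemma}
\begin{proof}
Fix $\sigma$. If $\X=\T$, multiply by $\varphi(x)$ and work on $\R$. By \eqref{phase}, the $j$-th $s$-derivative of $\zeta be^{ik\psi}$ is $O((K\theta^2)^j)$. Up to an error $O(N^{-100})$, this factor therefore has $s$-frequency at most $N^\e K\theta^2$. So the $(x,s)$-frequency $\mu$ of $Tg_S$ lies within $L=N^\e K\theta$ of $S$, and its time frequency is $-|\mu|^2+O(L^2)$. Apply Theorem \ref{BD}, and then the triangle inequality over the $O(N^{2\e})$ squares $S$ in each square of side $L$. Finally integrate in $\sigma$ and use Minkowski's inequality.
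\end{proof}

\begin{lemma}\label{bil}
Let $g,g'$ be supported in the same $\theta$-cap, and let each be supported in some $\theta$-square. Suppose that their $z$-supports are $\theta/2$-separated, or that $\theta=K^{-1/2}$. Then
\[
\|Tg\cdot Tg'\|_q\la K^{2-12/p}\|g\|_2\|g'\|_2 .
\]
\end{lemma}
\begin{proof}
Put $M=K\theta$ and $\ell=\min(\theta^{-2},M)$. Divide the $k$-range of each square into $n_0\sim M/\ell$ blocks $\alpha$ of length at most $\ell$. A subscript $\alpha$ denotes restriction to a block.

\emph{Step 1.} We claim that, for $h$ supported in one of these squares,
\begin{equation}\label{step1}
\|\varphi\,\U h\|_p\la K^{1-3/p}(\theta^2/n_0)^\kappa\Big(\sum_\alpha\|h_\alpha\|_2^q\Big)^{1/q}.
\end{equation}
First let $\|h\|_2=1$, with $h$ supported on $n$ blocks. Then $h$ involves $O(n\ell)=O(Mn/n_0)$ values of $k$.

If $\X=\R$, then $\|\varphi\,\U h\|_4^4\la\theta n\ell$. This follows from Lemma \ref{L4}(a) if $\ell=M$, and from Lemma \ref{L4}(c) if $\ell=\theta^{-2}$. Interpolation with the $L^3$ bound of Theorem \ref{T1} gives
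\[
\|\varphi\,\U h\|_{10/3}\la(K\theta^2n/n_0)^{1/10}.
\]
If $\X=\T$, interpolation between Lemma \ref{L4}(b) and the $L^{10/3}$ bound of Theorem \ref{T1} gives
\[
\|\varphi\,\U h\|_{7/2}\la M^{1/14}(Mn/n_0)^{1/14}.
\]
In both cases the right side equals $K^{1-3/p}(\theta^2n/n_0)^\kappa$.

For general $h$, order the blocks by decreasing norm. For dyadic $n$, let $h^{(n)}$ collect those of rank in $[n,2n)$. Since $n^\kappa\|h^{(n)}\|_2\lesssim(\sum\|h_\alpha\|_2^q)^{1/q}$, summing over $n$ proves \eqref{step1}.

\emph{Step 2.} Let $G_\alpha(y)=\|h^y_\alpha\|_2$, and define $G'_{\alpha'}$ from $g'$ in the same way. We claim that
\begin{equation}\label{step2}
\|G_\alpha G'_{\alpha'}\|_{L^q_y}\la K^{-6/p}\theta^{-4\kappa}\|g_\alpha\|_2\|g'_{\alpha'}\|_2 .
\end{equation}
Put $\xi=\theta\eta$ and $\rho=\cot s$. Cover the $y$-support by the tubes $\sigma=\theta(\nu+w)$, $|w|\le1$, where $\nu\in\Z^2$ and $\theta|\nu|\lesssim c$. By \eqref{phase},
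\[
\psi=\theta^2(-\nu\cdot\eta+\Psi_\nu),\qquad\Psi_\nu=-w\cdot\eta+\tfrac12\rho|\eta|^2+O_{C^\infty}(c).
\]
Let $\lambda_k=k\theta^2\ge1$. On the tube, up to a unimodular factor,
\[
h^y(\omega,k)=\theta^2\int e^{i\lambda_k\Psi_\nu}a_\nu\cdot e^{-i\lambda_k\nu\cdot\eta}g(\omega,k,\theta\eta)\,d\eta .
\]
The amplitudes $a_\nu$ are bounded in $C^\infty$. They include a cutoff in $\eta$, chosen so that in the separated case the amplitudes for $g$ and $g'$ have $\frac14$-separated supports.

The $j$-th $\eta$-derivatives of $e^{i\lambda_k\Psi_\nu}a_\nu$ are $O(\lambda_k^j)$. With an error $O(N^{-100}\|g_\alpha\|_2)$, we may thus replace $e^{-i\lambda_k\nu\cdot\eta}g_\alpha(\omega,k,\theta\eta)$ by its projection $g_\nu$ to $\eta$-frequencies at most $N^\e\lambda_k$. By Plancherel,
\[
\sum_\nu\|g_\nu\|_2^2\lesssim N^{2\e}\theta^{-2}\|g_\alpha\|_2^2 .
\]

On a block we have $\lambda_k=\lambda_\alpha+\beta_k$ with $0\le\beta_k\le1$. The identity
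\[
e^{i\beta_k\Psi_\nu}=1+i\int_0^1\one_{v<\beta_k}\Psi_\nu e^{iv\Psi_\nu}\,dv
\]
reduces us to the single frequency $\lambda_\alpha$, with amplitudes independent of $k$. Also $\lambda_{\alpha'}/\lambda_\alpha=1+O(c)$. The Hilbert-valued form of Theorem \ref{Lee} therefore applies. It bounds the $L^q$ norm of $G_\alpha G'_{\alpha'}$ on the tube by
\[
\la\theta^{4+2/q}(K\theta^2)^{-3/q}\|g_\nu\|_2\|g'_\nu\|_2 .
\]
If $\theta=K^{-1/2}$, this bound follows from Cauchy--Schwarz without any separation. Summing over $\nu$ by Cauchy--Schwarz gives \eqref{step2}.

\emph{Step 3.} For each $y$, apply H\"older's inequality in $(t,x)$ and \eqref{step1}. This gives
\[
\|Tg\cdot Tg'\|_q\la K^{2-6/p}(\theta^2/n_0)^{2\kappa}\Big(\sum_{\alpha,\alpha'}\|G_\alpha G'_{\alpha'}\|_q^q\Big)^{1/q}.
\]
Now use \eqref{step2} and $(\sum\|g_\alpha\|_2^q)^{1/q}\le n_0^\kappa\|g\|_2$. The powers of $\theta$ and $n_0$ cancel.
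\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We use the broad--narrow method of Bourgain and Guth \cite{BG}. Let $D(\theta)$ be the best constant in $\|Tg\|_p\le D(\theta)\|g\|_2$, for $g$ supported in a $\theta$-cap and a $\theta$-square. Let $A=N^\delta$ with $\delta>0$ small. If $\theta\le AK^{-1/2}$, the triangle inequality and the second case of Lemma \ref{bil} give $D(\theta)\la A^CK^{1-6/p}$.

Otherwise write $g=\sum g_\tau$, with $O(A^2)$ disjointly supported pieces, each in a $\theta/A$-cap $\tau$. Pointwise,
\[
|Tg|\lesssim\max_\tau|Tg_\tau|+A^2\max_{\tau,\tau'}|Tg_\tau\,Tg_{\tau'}|^{1/2},
\]
where the last maximum is over pairs whose centers are at a distance $\theta'\ge10\theta/A$. Such a pair lies in a $\theta'$-cap and is $\theta'/2$-separated. We estimate it by Lemma \ref{bil}, after splitting the square into $O(A^2)$ $\theta'$-squares. For the first term we use $\max_\tau|Tg_\tau|^p\le\sum_\tau|Tg_\tau|^p$ and Lemma \ref{dec}. Thus
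\[
D(\theta)\le C_\e N^\e\big(D(\theta/A)+A^CK^{1-6/p}\big).
\]
Take $\e=\delta^2$ and iterate at most $1/\delta$ times. We obtain $D(\theta)\lesssim_\delta N^{C\delta}K^{1-6/p}$. A final application of Lemma \ref{dec}, with $\theta\sim c$, proves \eqref{model}.
\end{proof}

\section{Well-posedness of the energy-critical NLS: Proof of Theorem \ref{T3}}\label{S5}

In this section $\delta>0$ is a small constant that may decrease from line to line, and all time intervals on $\M$ have length at most one.

\subsection{Bilinear Strichartz estimate}

\begin{proposition}\label{bs}
For $N_1\ge N_2$,
\[
\|e^{it\Delta}P_{N_1}f_1\cdot e^{it\Delta}P_{N_2}f_2\|_{L^2(\I\times\M)}\lesssim N_2\Big(\frac{N_2}{N_1}+\frac1{N_2}\Big)^\delta\|f_1\|_2\|f_2\|_2 .
\]
\end{proposition}
\begin{proof}
For $\X=\R$ this is \cite[Theorem 1.3]{DZZ}. Theorem \ref{T1} makes the same argument available for $\X=\T$, as follows. For $N_1\sim N_2$ use \eqref{str}, so assume $N_1\gg N_2$. By \cite[Lemma 3.6 and Theorem 1.1]{DZZ}, if $f\in E_k$, $f'\in E_{k'}$ and $k\ge k'$, then $ff'$ has spectrum in $[k-k',k+k']$, and
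\[
\|ff'\|_2\lesssim k'^{1/2}\|f\|_2\|f'\|_2 .
\]
Insert the factor $\varphi^2(t)$. By spatial orthogonality, we may localize $f_1$ to a square of side $N_2$ in $(\omega,k)$. By temporal orthogonality, we may localize it further to a slab of width $M=\max(1,N_2^2/N_1)$, normal to the center of the square.

Let $h_j(\omega,k)$ be the $L^2(\bS^3)$ norm of the $(\omega,k)$-component of the localized $f_j$. We apply Plancherel in $(t,x)$, Minkowski's inequality and the eigenfunction estimate. Since $\widehat\varphi\ge0$, this bounds the left side by $CN_2^{1/2}\|\varphi\,\U h_1\|_4\|\varphi\,\U h_2\|_4$. The slab has measure $O(MN_2)$, so $\|\U h_1\|_\infty\lesssim(MN_2)^{1/2}\|h_1\|_2$. Interpolation with \eqref{aniso} for some $p<4$ gives
\[
\|\varphi\,\U h_1\|_4\lesssim(M/N_2)^\delta N_2^{1/4}\|h_1\|_2 .
\]
Apply \eqref{aniso} with $p=4$ to $h_2$.
\end{proof}

\subsection{Local theory}
As in \cite{Her,DZZ}, define
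\[
\|u\|_{X^s}^2=\sum_NN^{2s}\|e^{-it\Delta}P_Nu\|_{U^2}^2,\qquad\|u\|_{Y^s}^2=\sum_NN^{2s}\|e^{-it\Delta}P_Nu\|_{V^2}^2 ,
\]
together with their restrictions to intervals. We use the following standard facts \cite{HHK,Her}. One has $X^s\subset Y^s\subset L^\infty H^s$, and $V^2_{rc}\subset U^p$ for $p>2$. The Duhamel integral $\mathcal I(F)$ satisfies
\[
\|\mathcal I(F)\|_{X^1(I)}\lesssim\sup_{\|v\|_{Y^{-1}}\le1}\Big|\int_{I\times\M}F\bar v\Big| .
\]
Theorem \ref{T2} therefore gives
\begin{equation}\label{Yp}
\|P_Nu\|_{L^p(I\times\M)}\lesssim N^{2-6/p}\|P_Nu\|_{Y^0},\qquad p>\tfrac72 .
\end{equation}
Following \cite{IPa}, put
\[
\|u\|_{Z^s(I)}^4=\sum_NN^{4s-2}\|P_Nu\|_{L^4(I\times\M)}^4 .
\]
Then $\|u\|_{Z^s}\lesssim\|u\|_{Y^s}$. Also $\|u\|_{L^6}\lesssim\|u\|_{Y^1}$: expand $|u|^6$, and put the two lowest frequencies in $L^\infty$ and the others in $L^4$.

Proposition \ref{bs} transfers to $U^2\times U^2$. On $U^4\times U^4$ the same product is bounded with the constant $\min\{(N_1N_2)^{1/2},N_2^2\}$. Interpolation \cite[Proposition 2.20]{HHK} gives the estimate on $V^2\times V^2$, at the cost of logarithms of $\min(N_1/N_2,N_2)$. These are absorbed by decreasing $\delta$. Bernstein's inequality also gives the constant $|I|^{1/2}N_2^2$. Altogether, for $N'\lesssim N$,
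\begin{equation}\label{Yb}
\begin{gathered}
\|P_Nu\,P_{N'}v\|_{L^2(I\times\M)}\lesssim N'\,\Gamma(N,N')\|P_Nu\|_{Y^0}\|P_{N'}v\|_{Y^0},\\
\Gamma(N,N')=(N'/N)^\delta+\min\{N'^{-\delta},|I|^{1/2}N'\}.
\end{gathered}
\end{equation}

\begin{lemma}\label{quad}
For $R\ge1$, with any of the factors conjugated,
\[
\Big|\int_{I\times\M}u_0u_1u_2u_3\Big|\lesssim(R^{-\delta}+|I|^\delta)\|u_0\|_{Y^{-1}}\prod_{j=1}^3\|u_j\|_{Y^1}+C_R\|u_0\|_{Z^{-1}(I)}\prod_{j=1}^3\|u_j\|_{Z^1(I)} .
\]
\end{lemma}
\begin{proof}
Decompose into frequencies $N_0$ and $N_1\ge N_2\ge N_3$. The two largest must be comparable. Let
\[
\Pi=N_0^{-1}\|P_{N_0}u_0\|_{Y^0}\prod_{j=1}^3N_j\|P_{N_j}u_j\|_{Y^0}.
\]
If $N_0\sim N_1$, pair $u_0$ with $u_2$ and $u_1$ with $u_3$. By \eqref{Yb}, the term is $O(\Gamma(N_0,N_2)\Gamma(N_1,N_3)\Pi)$. If $N_0\ll N_1\sim N_2$, pair $u_1$ with $u_0$ and $u_2$ with $u_3$. The term is then $O((N_0/N_1)^2\Gamma(N_2,N_3)\Pi)$. We have
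\[
\sum_{N'\lesssim N/R}\Gamma(N,N')\lesssim R^{-\delta}+|I|^{\delta/4}.
\]
So Cauchy--Schwarz in the two largest frequencies handles all terms with $\min(N_0,N_3)\le N_1/R$. In the remaining terms all frequencies are within a factor $O(R)$ of each other, and we use H\"older's inequality in $L^4$ and in $\ell^4$.
\end{proof}

Write $u=e^{it\Delta}u_0+w$. The $Z^1(I)$ norm of a fixed element of $Y^1$ tends to zero with $|I|$. By Lemma \ref{quad}, each trilinear term that contains $e^{it\Delta}u_0$ therefore has a small coefficient on short intervals. The contraction principle gives a local solution in $CH^1\cap X^1$, with Lipschitz dependence near $u_0$. The same estimate gives uniqueness. Persistence of regularity and the conservation laws follow from \eqref{Yb} as in \cite[Section 6.2]{DZZ} and \cite{HTT11}; that derivation uses only \eqref{Yb} and the Bernstein and Sobolev inequalities.

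\begin{lemma}\label{ctrl}
If a solution on a compact interval $I$ has $\|u\|_{L^\infty H^1}\le L$ and $\|u\|_{Z^1(I)}\le A$, then $\|u\|_{X^1(I)}\le C(L,A)$. A solution on $[T_0,T_*)$ with these two bounds extends beyond $T_*$.
\end{lemma}
\begin{proof}
For $I=[a,b]$, put $\mathcal N(T)=\|\mathcal I(\one_{[a,T]}|u|^2u)\|_{X^1(I)}$. By Lemma \ref{quad}, this function is continuous, vanishes at $a$, and satisfies
\[
\mathcal N\lesssim(R^{-\delta}+|I|^\delta)(L+\mathcal N)^3+C_RA^3 .
\]
Choose $R$ in terms of $L$. If $|I|$ and $A$ are small in terms of $L$, continuity gives $\mathcal N\le L$. The general case follows by subdividing $I$. For the last claim, Lemma \ref{quad} on $[t,t']$ shows that $e^{-it\Delta}u(t)$ is Cauchy in $H^1$ as $t\to T_*$.
\end{proof}

\subsection{Euclidean limits}
We quote the Euclidean theory in the following form. The defocusing case is \cite{RV}. The focusing case is Dodson's theorem \cite{Dod}, in the kinetic energy formulation of Killip and Visan \cite{KV10}.

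\begin{theorem}\label{euc}
Let $v$ be a strong solution of the cubic NLS on $J\times\R^4$, with $\sup_J\|\nabla v\|_2\le L_0$. In the focusing case assume $L_0<\|\nabla W\|_2$. Then $\|v\|_{L^6(J\times\R^4)}\le C(L_0)$.
\end{theorem}

By the Euclidean Strichartz estimates, $v_-=\lim_{s\to\inf J}e^{-is\Delta}v(s)$ then exists in $\dot H^1$, and the norms of $\nabla v$ in $L^\infty L^2$ and $L^4L^{8/3}$ are at most $C(L_0)\|\nabla v_-\|_2$. By Bernstein's inequality,
\begin{equation}\label{eucZ}
\|\nabla v\|_{L^\infty L^2}^4+\sum_{K\in2^\Z}K^2\|\dot P_Kv\|_{L^4(J\times\R^4)}^4\le C(L_0)\|\nabla v_-\|_2^4 .
\end{equation}

Call a solution on $\M$ \emph{admissible} if $\|u\|_{L^\infty H^1}\le L$ and $\|\nabla u\|_{L^\infty L^2}\le L_0$. Here $L$ is fixed, and $L_0$ is fixed as in Theorem \ref{euc}. In the rest of this subsection, $u_n$ are admissible solutions on $I_n=[0,\tau_n]$, with $\tau_n\to0$ and $\|u_n\|_{Z^1(I_n)}=A$. By Lemma \ref{ctrl} they are bounded in $X^1(I_n)$. We pass to subsequences freely.

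A \emph{frame} is a sequence $(N_n,t_n,z_n)\in2^{\mathbb N}\times I_n\times\M$ with $N_n\to\infty$. Two frames are \emph{orthogonal} if $\varrho\to\infty$ along them, where
\[
\varrho\big((N,t,z),(N',t',z')\big)=|\log(N/N')|+N^2|t-t'|+N\operatorname{dist}(z,z').
\]
Given a frame, define
\[
\cR_nu(s,\zeta)=N_n^{-1}u\big(t_n+N_n^{-2}s,\ \exp_{z_n}(\zeta/N_n)\big).
\]
We may assume that the intervals $J_n=N_n^2(I_n-t_n)$ converge to a closed interval $J\ni0$, which may be a point or unbounded.

\begin{lemma}\label{lim}
Along a subsequence there is a strong Euclidean solution $v$ on $J$, with $\|\nabla v\|_{L^\infty L^2}\le L_0$, that has the following properties. Whenever $J_n\ni s_n\to s$, we have $\cR_nu_n(s_n)\rightharpoonup v(s)$ in $H^1_{\rm loc}$. Moreover, for $K\in2^\Z$, the functions $\cR_nP_{KN_n}u_n(s_n)$ converge pointwise and boundedly to $\dot P_Kv(s)$.
\end{lemma}
\begin{proof}
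The functions $\cR_nu_n$ solve the NLS for metrics that converge locally smoothly to the flat one. On every ball they are bounded in $L^\infty(\dot H^1\cap L^4)\cap L^6_{s,\zeta}$, with a bound independent of the ball for large $n$. Their time derivatives are bounded in $H^{-1}_{\rm loc}$. By Arzel\`a--Ascoli, a subsequence converges locally uniformly in $s$, with values in $L^3_{\rm loc}$. The limit is a weakly continuous distributional solution $v\in L^\infty\dot H^1\cap L^6$.

Let $\tilde v$ be the local strong solution that equals $v$ at some time, and let $w=v-\tilde v$. Then $w$ is the Duhamel integral of a function in $L^2_{s,\zeta}$, so $w\in L^3_{s,\zeta}$ on bounded intervals. The Strichartz estimate gives
\[
\|w\|_3\lesssim(\|v\|_6^2+\|\tilde v\|_6^2)\|w\|_3 ,
\]
so $w=0$ on a short interval. Thus $v$ is a strong solution. The last claim follows from the decay and convergence of the kernels in Section \ref{S2}, and from the uniform $L^4$ bound.
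\end{proof}

\begin{lemma}\label{bessel}
If $v^1,\dots,v^m$ are the limits in pairwise orthogonal frames, then $\sum_j\|\nabla v^j_-\|_2^2\le L_0^2$.
\end{lemma}
\begin{proof}
Fix one frame and $\psi\in C_c^\infty(\R^4)$. Let $\Psi_n$ be the free wave on $\M$ such that $\Psi_n(t_n)$ is supported near $z_n$ and $\cR_n\Psi_n(0)=\psi$. It has three properties.

(i) If $s_n\to s$, then $\cR_n\Psi_n(s_n)\rightharpoonup e^{is\Delta}\psi$, by the compactness argument above. Since $\|\nabla\Psi_n\|_2\to\|\nabla\psi\|_2$, the gradients converge strongly, and none of their $L^2$ mass escapes to infinity.

(ii) We have $N\|P_N\Psi_n\|_2\lesssim\min(N/N_n,N_n/N)$. Indeed, $\|\Psi_n\|_2\lesssim N_n^{-1}$ and $\|\Delta\Psi_n\|_2\lesssim N_n$.

(iii) Let $I_n^T=\{t\in I_n:|t-t_n|\ge TN_n^{-2}\}$. We have $\|\Psi_n(t_n)\|_1\lesssim N_n^{-3}$ and $\tau_n\to0$. So Lemma \ref{disp} and \eqref{ext} give $|P_N\Psi_n|\lesssim N_n/T$ on $I_n^T$, for large $n$ and for $N/N_n$ in any fixed compact subset of $(0,\infty)$. Interpolating with \eqref{Yp} for some $p<4$, and using (ii), we obtain
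\[
\lim_{T\to\infty}\limsup_n\|\Delta\Psi_n\|_{Z^{-1}(I_n^T)}=0 .
\]

Put $a_n(t)=\langle\nabla u_n(t),\nabla\Psi_n(t)\rangle$. We claim that
\begin{equation}\label{ws}
a_n(0)\to\langle\nabla v_-,\nabla\psi\rangle .
\end{equation}
If $\inf J>-\infty$, this follows from (i) and Lemma \ref{lim}. Otherwise the same two facts give, for each $T$,
\[
a_n(t_n-TN_n^{-2})\to\langle\nabla e^{iT\Delta}v(-T),\nabla\psi\rangle .
\]
By the equation,
\[
|a_n(t_n-TN_n^{-2})-a_n(0)|=\Big|\int_0^{t_n-TN_n^{-2}}\langle|u_n|^2u_n,\Delta\Psi_n\rangle\,dt\Big| .
\]
By Lemma \ref{quad}, (ii) and (iii), this tends to zero as $n\to\infty$, then $T\to\infty$, then $R\to\infty$. This proves \eqref{ws}.

Next, waves $\Psi_n,\Psi_n'$ attached to orthogonal frames satisfy $\langle\nabla\Psi_n,\nabla\Psi_n'\rangle\to0$. This pairing is independent of time, and we evaluate it at $t_n'$. If the scales diverge, use (ii). If the scales are comparable and $N_n^2|t_n-t_n'|\to\infty$, use (ii), the pointwise bound in (iii), and $\|\Delta\Psi_n'(t_n')\|_1\lesssim N_n^{-1}$. In the remaining case $N_n\operatorname{dist}(z_n,z_n')\to\infty$, and we use (i).

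Now choose $\psi^j$ with $\|\nabla\psi^j\|_2=1$. Bessel's inequality for $\nabla u_n(0)$, together with \eqref{ws}, gives $\sum_j|\langle\nabla v_-^j,\nabla\psi^j\rangle|^2\le L_0^2$. Take the supremum over the $\psi^j$.
\end{proof}

\subsection{The a priori bound}

\begin{proposition}\label{ap}
There are $\tau>0$ and $A<\infty$, depending only on $L$ and $L_0$, such that every admissible solution on a compact interval $I$ with $|I|\le\tau$ satisfies $\|u\|_{Z^1(I)}\le A$.
\end{proposition}
\begin{proof}
Let $A^4=1+C(L_0)L_0^4$, with the constant from \eqref{eucZ}. Suppose that no $\tau$ works. After translating and shrinking the intervals, we obtain a sequence $u_n$ as in the previous subsection. For $\eta>0$, let
\[
\mathcal B_n=\{(N,t,z):\ N\ge\tau_n^{-1/4},\ t\in I_n,\ |P_Nu_n(t,z)|>\eta N\}.
\]
For a frame chosen from these sets, the limit satisfies $|\dot P_1v(0,0)|\ge\eta$. Hence $\|\nabla v_-\|_2\gtrsim_{L_0}\eta$ by \eqref{eucZ}. By Lemma \ref{bessel}, the number of pairwise orthogonal such frames is bounded.

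Select such frames one at a time, passing to a subsequence at each step, until no further one can be added. Then there are $m\ge0$ frames and a number $R$ such that, for large $n$, each point of $\mathcal B_n$ lies within $\varrho$-distance $R$ of one of them.

We split the sum $A^4=\sum_NN^2\int|P_Nu_n|^4$ into three parts. By Sobolev's inequality, the frequencies $N<\tau_n^{-1/4}$ contribute $O(\tau_n^{1/2}L^4)$. By dominated convergence, Lemmas \ref{lim} and \ref{bessel}, and \eqref{eucZ}, the contribution of $\mathcal B_n$ has limit superior at most
\[
\sum_{j=1}^m\sum_KK^2\|\dot P_Kv^j\|_4^4\le C(L_0)\sum_j\|\nabla v^j_-\|_2^4\le C(L_0)L_0^4 .
\]
On the rest we have $|P_Nu_n|\le\eta N$. By \eqref{Yp} with $p=\frac{15}4$, this part contributes at most
\[
\eta^{4-p}\sum_NN^{6-p}\|P_Nu_n\|_p^p\le C(L,A)\,\eta^{1/4}.
\]
Thus $1\le C(L,A)\eta^{1/4}$ for every $\eta>0$, which is a contradiction.
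\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
In the defocusing case, the conservation laws show that the maximal solution is admissible for some $L$ and $L_0$. In the focusing case, put $Y=\|\nabla W\|_2^2$ and $y(t)=\|\nabla u(t)\|_2^2+c_\M\|u(t)\|_2^2$. By \eqref{sob},
\[
\frac y2-\frac{y^2}{4Y}\le E(u_0)+c_\M M(u_0)<\frac Y4 .
\]
Since $y(0)<Y$, continuity gives $\sup_ty(t)<Y$, so the solution is again admissible. Proposition \ref{ap} and Lemma \ref{ctrl} now exclude a finite forward lifespan, and time reversal excludes a finite backward one. The remaining assertions follow by iterating the local theory along the orbit, which is compact in $H^1$ over compact time intervals.
\end{proof}

\section{Open problems}\label{S6}

\subsection{The remaining $N^\e$ losses}
We have not removed the factor $N^\e$ from Theorem \ref{T2} on $\R\times\bS^3$ for $2<p\le\frac{10}3$, or from Theorem \ref{T1} on $\R\times\T$ for $2<p\le3$. By Remark \ref{rudin}, the second problem contains a case of Rudin's conjecture.

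\subsection{The optimal range in the compact case}
We do not expect $p_\T=\frac{10}3$ and $r_\T=\frac72$ to be optimal. The natural values are $3$ and $\frac{10}3$, the latter as suggested in \cite[Remark 7.1]{DZZ}. One source of loss is the bound $A_q\one_\Sigma\le\lambda^{-2}A_q|u|^2$ in Section \ref{S3}, which makes no use of the equidistribution of $\Sigma$ among the cosets.

\begin{thebibliography}{99}
\bibitem{BS} M. Blair and C. Sogge, \emph{On Kakeya--Nikodym averages, $L^p$-norms and lower bounds for nodal sets of eigenfunctions in higher dimensions}, J. Eur. Math. Soc. 17 (2015).
\bibitem{Bou89} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. 67 (1989).
\bibitem{Bou93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).
\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
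\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Multilinear eigenfunction estimates and global existence for the three dimensional nonlinear Schr\"odinger equations}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem{Dem} C. Demeter, \emph{Sharp $\Lambda(4)$ for squares}, arXiv:2612.12411.
\bibitem{DZZ} Y. Deng, Y. Zhang and Z. Zhao, \emph{Sharp bilinear eigenfunction estimate, anisotropic Strichartz estimate, and energy-critical NLS}, arXiv:2509.09565.
\bibitem{Dod} B. Dodson, \emph{Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem{GZZ} S. Gan, C. Zhang and Z. Zhu, \emph{Sharp endpoint multilinear estimates for oscillatory integrals and spectral clusters}, arXiv:2606.26550.
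\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e C 26 (2009).
\bibitem{HB} D. R. Heath-Brown, \emph{The square sieve and consecutive square-free numbers}, Math. Ann. 266 (1984).
\bibitem{HV} E. Hebey and M. Vaugon, \emph{Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev}, Ann. Inst. H. Poincar\'e C 13 (1996).
\bibitem{Her} S. Herr, \emph{The quintic nonlinear Schr\"odinger equation on three-dimensional Zoll manifolds}, Amer. J. Math. 135 (2013).
\bibitem{HS} S. Herr and N. Strunk, \emph{The energy-critical nonlinear Schr\"odinger equation on a product of spheres}, Math. Res. Lett. 22 (2015).
\bibitem{HTT11} S. Herr, D. Tataru and N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\T^3)$}, Duke Math. J. 159 (2011).
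\bibitem{HTT14} S. Herr, D. Tataru and N. Tzvetkov, \emph{Strichartz estimates for partially periodic solutions to Schr\"odinger equations in 4d and applications}, J. Reine Angew. Math. 690 (2014).
\bibitem{HuS} X. Huang and C. Sogge, \emph{Strichartz estimates for the Schr\"odinger equation on Zoll manifolds}, arXiv:2505.00884.
\bibitem{IPa} A. Ionescu and B. Pausader, \emph{Global well-posedness of the energy-critical defocusing NLS on $\R\times\T^3$}, Comm. Math. Phys. 312 (2012).
\bibitem{IPb} A. Ionescu and B. Pausader, \emph{The energy-critical defocusing NLS on $\T^3$}, Duke Math. J. 161 (2012).
\bibitem{KV10} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010).
\bibitem{KV16} R. Killip and M. Visan, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. 23 (2016).
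\bibitem{Kw} B. Kwak, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\T^d$}, arXiv:2411.18163.
\bibitem{Lee} S. Lee, \emph{Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces}, J. Funct. Anal. 241 (2006).
\bibitem{PTW} B. Pausader, N. Tzvetkov and X. Wang, \emph{Global regularity for the energy-critical NLS on $\bS^3$}, Ann. Inst. H. Poincar\'e C 31 (2014).
\bibitem{Rud} W. Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. 9 (1960).
\bibitem{RV} E. Ryckman and M. Visan, \emph{Global well-posedness and scattering for the defocusing energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$}, Amer. J. Math. 129 (2007).
\bibitem{TT} H. Takaoka and N. Tzvetkov, \emph{On 2D nonlinear Schr\"odinger equations with data on $\R\times\T$}, J. Funct. Anal. 182 (2001).
\bibitem{Yue} H. Yue, \emph{Global well-posedness for the energy-critical focusing nonlinear Schr\"odinger equation on $\T^4$}, J. Differential Equations 280 (2021).
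\bibitem{Zh} Y. Zhang, \emph{Local well-posedness for nonlinear Schr\"odinger equations on compact product manifolds}, arXiv:2503.09442.
\end{thebibliography}
\end{document}
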